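\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\e{\varepsilon}
\def\p{\partial}
\def\s{\sigma}
\def\LL{{\mathcal L}}
\def\MM{{\mathcal M}}
\def\QQ{{\mathcal Q}}
\def\GG{{\mathcal G}}
\def\RR{{\mathcal R}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Graphs with nonvanishing mean Levi curvature]
{Smoothness of Lipschitz graphs with nonvanishing\\
mean Levi curvature in $\C^{n+1}$, $n>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Levi curvature, degenerate elliptic equations, viscosity
solutions, nonlinear vector fields}

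\begin{abstract}
We show that, in every dimension, a Lipschitz graph in $\C^{n+1}$ is smooth
if its mean Levi curvature is prescribed, in the viscosity sense, by a smooth
function without zeros.
\end{abstract}
\maketitle

\section{Introduction}

The tangent space of a real hypersurface $M\subset\C^{n+1}$ splits into a
complex subspace $H$, of real dimension $2n$, and the line spanned by
$T=J\nu$. Here $\nu$ is the unit normal and $J$ is multiplication by $i$. We
write the points of $\C^{n+1}$ as $(z,t+is)$, with $z\in\C^n=\R^{2n}$. We put
$N=2n+1$, $x=(z,t)$, and consider graphs
$$M=\{(x,s):\ s=u(x),\ x\in\Omega\subset\R^N\}.$$
For $p=(p',q)\in\R^{2n}\times\R$ let
$$a(p)=(J-q)^{-1}p',\qquad W(p)=\sqrt{1+|p|^2}.$$
The nonlinear vector fields
\begin{equation}\label{fields}
X_j=\p_j+a_j(Du)\,\p_t,\qquad j=1,\dots,2n,
\end{equation}
lift to a basis of $H$. In this basis the Euclidean metric has matrix
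$G(a)=I+a\otimes a+Ja\otimes Ja$, whose inverse we denote by $G^{jl}$.

Up to normalization, the \emph{mean Levi curvature} of $M$ is the trace on $H$
of the second fundamental form $h$. Prescribing it leads to the equation
\begin{equation}\label{main}
E(Du,D^2u):=\frac1{W(Du)}\sum_{j,l=1}^{2n}G^{jl}(a(Du))\,D^2u(X_j,X_l)=k(x,u).
\end{equation}
This quasilinear equation is nowhere elliptic. A continuous function $u$ is a
\emph{viscosity subsolution} if $E(D\psi,D^2\psi)\ge k(x,u(x))$ whenever $\psi$
is smooth and $u-\psi$ has a local maximum at $x$. Supersolutions and solutions
are defined accordingly.

Levi curvature equations go back to work on envelopes of holomorphy
\cite{BG,ST}; see \cite{Mo} for a survey, \cite{MLa} for comparison theorems
and \cite{HK} for the associated flow. Lipschitz viscosity solutions of the
Dirichlet problem were constructed by Slodkowski and Tomassini \cite{ST} for
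$n=1$, and by Martino and Montanari \cite{MM} for general $n$. They arise as
limits of solutions of elliptic problems. The regularization that we shall use
restores the missing direction with a small weight:
\begin{equation}\label{maine}
\tr h-(1-\e)\,h(T,T)=k(x,u),\qquad 0<\e\le1 .
\end{equation}

\begin{definition}\label{vvs}
A function $u$ is a \emph{vanishing viscosity solution} of \eqref{main} in an
open set $O$ if there are $L>0$, $\e_i\to0$ and solutions $u_i\in C^\infty(O)$
of \eqref{maine} with $\e=\e_i$, such that $|Du_i|\le L$ and $u_i\to u$
uniformly in $O$.
\end{definition}

In $\C^2$ the interior regularity is understood. Following \cite{Ci,CM1},
Citti, Lanconelli and Montanari \cite{CLM} proved that Lipschitz limits of
elliptic regularizations are smooth when $k\ne0$. For $n>1$ the available
results start from classical solutions with H\"older continuous second
derivatives: see \cite{CM2} for an equation of trace type and \cite{ML} for the
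Levi--Monge--Amp\`ere equation. For the latter equation the analogue of
\cite{CLM} is false \cite{GLM}. For \eqref{main} with $n>1$ it has remained
open, and to our knowledge it was not known whether Lipschitz solutions are
$C^1$. We settle this question.

\begin{theorem}\label{thm}
Let $n\ge1$, let $\Omega\subset\R^{2n+1}$ be open and let
$k\in C^\infty(\Omega\times\R)$. If $u$ is a locally Lipschitz viscosity
solution of \eqref{main}, and $k(x,u(x))\neq0$ for all $x\in\Omega$, then
$u\in C^\infty(\Omega)$.
\end{theorem}

No pseudoconvexity is assumed, and $u$ is not required to come with an
approximating sequence. In particular the theorem applies to the Dirichlet
problem.

\begin{corollary}
If the prescribed curvature is smooth and has no zeros, the solutions of the
Dirichlet problem constructed in \cite{MM} are smooth in the interior.
\end{corollary}

\begin{proof}
They are Lipschitz viscosity solutions of \eqref{main}, up to the
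normalization of $k$, so Theorem \ref{thm} applies.
\end{proof}

The condition on $k$ cannot be dropped, since every Lipschitz function of $t$
alone solves \eqref{main} with $k=0$. For $n=1$ our argument gives a different
proof of the theorem of \cite{CLM}. We do not treat merely continuous
solutions, or regularity at the boundary.

\bigskip
Our starting point is the work of Capogna, Citti and Manfredini \cite{CCM} on
minimal intrinsic graphs in Heisenberg groups. They differentiate an elliptic
regularization both horizontally and vertically, and observe that the vertical
derivative of the horizontal gradient is a horizontal derivative of the
vertical one. Horizontal estimates for the two quantities therefore combine to
control the horizontal gradient in all directions, uniformly in $\e$, before
any subelliptic theory is used. The counterpart of their identity for
\eqref{main} is
\begin{equation}\label{key}
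(J-u_t)\,\p_ta=(X_1u_t,\dots,X_{2n}u_t).
\end{equation}
Geometrically, every entry of $h$ except $h(T,T)$ is a horizontal derivative
of $\nu$.

The new difficulty lies in the brackets $[X_j,X_l]$. In \cite{CCM} they are
bounded by the Lipschitz norm, and in \cite{CLM} by the equation. For $n>1$
they form the whole Levi matrix, of which only the trace is known. We therefore
use \eqref{key} inside a maximum principle for the largest principal curvature,
instead of an integral estimate. We first show that Lipschitz viscosity
solutions are locally vanishing viscosity solutions. Taking $k>0$, the proof
then has two steps.

\smallskip
{\bf STEP 1} From Lipschitz to $C^1$. The complex tangent spaces of the
approximating graphs are asymptotically equicontinuous. Once they oscillate
little, the principal curvatures are bounded above, uniformly in $\e$. Since the
trace is prescribed, this bounds the Levi form. A comparison with smooth
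solutions of a limit equation then excludes corners.

{\bf STEP 2} From $C^1$ to $C^\infty$. A Bernstein argument bounds all
derivatives in terms of the second ones. After an anisotropic dilation, where
\eqref{key} is used again, it shows that unbounded second derivatives would
contradict Step 1.

\smallskip
Two further devices are borrowed. Dividing a curvature by a function of the
normal is classical for graphs, see \cite{EH}. The coupling of horizontal and
full gradients in Step 2 is in the spirit of \cite{BaG}.

\section{Notations and known results}

\subsection{Vector fields}
For $\xi\in\R^{2n}$ let $X_\xi=\sum\xi_jX_j$, and write $a=a(Du)$. Since
$D_zu+u_ta=Ja$, we have $X_\xi u=Ja\cdot\xi$. Thus $H$ is the complex
hyperplane
$$\Pi(a)=\{(\xi,\ a\cdot\xi+i\,Ja\cdot\xi):\ \xi\in\R^{2n}\}.$$
The level sets of $p\mapsto a(p)$ are straight lines, and
$W^2=(1+q^2)(1+|a|^2)$. We choose $\nu=(Du,-1)/W$, so that $h$ is the lift of
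$D^2u/W$. The projection of $T$ to $\R^N$ is
$$\tau=W^{-1}\big(X_{Jp'}+(1+|a|^2)\p_t\big),\qquad p=Du .$$
The matrix $S=G^{-1/2}$ commutes with $J$. Put $\s_j(p)=X_{S(a)e_j}$ for
$j\le2n$ and $\s_N(p)=\sqrt\e\,\tau$. Then \eqref{maine} reads
\begin{equation}\label{sumsq}
\sum_{j=1}^ND^2u(\s_j,\s_j)=k(x,u)\,W(Du).
\end{equation}

\begin{lemma}\label{ident}
Let $u$ be a smooth function. For every $v\in\R^N$,
\begin{equation}\label{da}
(J-u_t)\,\p_va=\big(D^2u(v,X_j)\big)_{j=1,\dots,2n}.
\end{equation}
If $S$ is a constant matrix commuting with $J$, then
\begin{equation}\label{bracket}
\sum_{j=1}^{2n}[X_{Se_j},X_{JSe_j}]
=-\frac2{1+u_t^2}\sum_{j=1}^{2n}D^2u(X_{Se_j},X_{Se_j})\,\p_t .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $D_zu=(J-u_t)a$ gives \eqref{da}, of which \eqref{key} is the
case $v=\p_t$. We have
$[X_\xi,X_{J\xi}]=(J\xi\cdot X_\xi a-\xi\cdot X_{J\xi}a)\p_t$. By \eqref{da} and
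$(J-q)^{-1}=-(J+q)/(1+q^2)$, the coefficient of $\p_t$ equals
$$-\big(D^2u(X_\xi,X_\xi)+D^2u(X_{J\xi},X_{J\xi})\big)/(1+u_t^2).$$
Now sum over $\xi=Se_j$.
\end{proof}

\subsection{Anisotropic dilations}
Given $x_1=(z_1,t_1)$, $a_1\in\R^{2n}$ and $r>0$, set
\begin{equation}\label{dil}
\begin{split}
\Psi(z,t)&=(z_1+rz,\ t_1+r\,a_1\cdot z+r^2t),\\
\tilde u&=r^{-2}\big(u\circ\Psi-u(x_1)-r\,Ja_1\cdot z\big).
\end{split}
\end{equation}
Let $\tilde a=a(D\tilde u)$ and let $\tilde X_j$ be the fields \eqref{fields} of
$\tilde u$. Evaluating $u$ and $a$ at $\Psi(z,t)$, we have $\tilde u_t=u_t$ and
$a=a_1+r\tilde a$. Moreover $\Psi$ sends $\tilde X_j$ to $rX_j$ and $\p_t$ to
$r^2\p_t$. Hence
\begin{equation}\label{scale}
\begin{gathered}
D^2\tilde u(\tilde X_j,\tilde X_l)=D^2u(X_j,X_l),\\
D^2\tilde u(\tilde X_j,\p_t)=rD^2u(X_j,\p_t),\qquad \tilde u_{tt}=r^2u_{tt}.
\end{gathered}
\end{equation}
Equation \eqref{sumsq} becomes
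$\sum_j D^2\tilde u(\tilde\s_j,\tilde\s_j)=kW$, where
\begin{equation}\label{tsigma}
\tilde\s_j=\tilde X_{S(a)e_j}\ \ (j\le2n),\qquad
\tilde\s_N=W^{-1}\Big(\sqrt\e\,\tilde X_{Jp'}+\frac{\sqrt\e}r(1+|a|^2)\p_t\Big).
\end{equation}
Here $a=a_1+r\tilde a$, $p'=(J-\tilde u_t)a$, $W=W(p',\tilde u_t)$, and $k$ is
evaluated at $(\Psi,\ u(x_1)+rJa_1\cdot z+r^2\tilde u)$.

\subsection{Linearized operators}
If $u$ solves $\sum_jD^2u(\s_j,\s_j)=f$, where $\s_j$ and $f$ are functions of
$(x,u,p)$, we call \emph{linearization} the operator
$$\MM\psi=\sum_jD^2\psi(\s_j,\s_j)+b\cdot D\psi,\qquad
b=2\sum_jD^2u(\p_p\s_j,\s_j)-\p_pf .$$
It satisfies $\MM(\psi^2)=2\psi\MM\psi+2\sum_j(\s_j\cdot D\psi)^2$. Put
$\QQ=\sum_j|D^2u\,\s_j|^2$. For solutions of \eqref{sumsq} with $|Du|\le L$ we
have, with $C=C(n,L)$,
\begin{equation}\label{lin}
|b|\le C(\sqrt\QQ+|k|),\qquad |\MM Du|\le C|Dk| .
\end{equation}

We also need an invariant version. Let $M$ be a smooth solution of
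\eqref{maine}, with Levi-Civita connection $\nabla$ and shape operator
$A=D\nu$. Let $\Pi_H$ be the orthogonal projection on $H$, and put
$$\theta=1-\e,\qquad \varphi=J\Pi_H,\qquad P=\Pi_H+\e\,T\otimes T,\qquad
Q=\tr(PA^2).$$
The tensor $\varphi$ is skew, and the equation is $\tr(Ph)=k$. Taking
tangential parts in the derivatives of $T=J\nu$ and
$\varphi V'=JV'+\la V',T\ra\nu$, we find
\begin{equation}\label{struct}
\nabla_VT=\varphi AV,\qquad
(\nabla_V\varphi)V'=\la V',T\ra AV-h(V,V')T .
\end{equation}
By the Codazzi equation $\nabla h$ is totally symmetric. Together with the
Gauss equation this gives Simons' identity
\begin{equation}\label{simons}
(\nabla_V\nabla_Vh)(e,e)=(\nabla_e\nabla_eh)(V,V)+h(V,V)|Ae|^2-h(e,e)|AV|^2 .
\end{equation}
Define
$$\LL f=\tr(P\nabla^2f)+2\theta\la\varphi AT,\nabla f\ra,\qquad
|V|_P^2=\la PV,V\ra .$$
One derivative of the equation gives
$\tr(P\nabla_Vh)=Vk-2\theta\la A\varphi AT,V\ra$. Hence the position vector $Y$
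and the normal satisfy
\begin{equation}\label{jacobi}
\LL Y=-k\nu+2\theta\varphi AT,\qquad \LL\nu=\nabla k-Q\nu .
\end{equation}

Let $\Theta$ be the Hilbert--Schmidt norm of the restriction of $h$ to
$H\times H$, so that $\Theta\le\sqrt Q$. For unit tangent vectors $V,V'$,
\begin{equation}\label{skew}
|\varphi AV|\le\sqrt Q,\qquad |\la\varphi AV,AV'\ra|\le3\Theta\sqrt Q .
\end{equation}
The first inequality is the invariant form of \eqref{key}: by symmetry,
$\Pi_HA$ has the same norm as $A\Pi_H$. For the second, note that $\Pi_HAV$
differs from $\la V,T\ra\Pi_HAT$ by a vector of length at most $\Theta$, and
that $\la\varphi AT,AT\ra=0$.

\subsection{Known results}
Besides Schauder theory and the stability of viscosity solutions under uniform
limits, we use the following facts.

(A) \cite[Theorem 3.2]{CIL}. Let $w_1,w_2$ be continuous and let
$w_1(x)-w_2(y)-|x-y|^2/\delta$ have a local maximum at $(x,y)$. Then there are
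matrices $\mathcal X\le\mathcal Y$ such that, with $p=2(x-y)/\delta$, the pair
$(p,\mathcal X)$ lies in the closed superjet of $w_1$ at $x$ and
$(p,\mathcal Y)$ lies in the closed subjet of $w_2$ at $y$.

(B) \cite[Theorems 13.6 and 11.3]{GT}. For $C^2$ solutions of a uniformly
elliptic equation $a^{jl}(Dw)w_{jl}=f(x,w,Dw)$ with $C^1$ data, a $C^1$ bound
implies an interior $C^{1,\alpha}$ bound. A compact map $\mathcal T$ of a
Banach space has a fixed point if the solutions of $w=\lambda\mathcal Tw$,
$0\le\lambda\le1$, form a bounded set.

(C) \cite[Th\'eor\`eme 2.1]{Bo}. Let $\Gamma\subset\R^N$ be closed and let $X$
be a smooth vector field. Suppose that $X(x_1)\cdot(x_1-y)=0$ whenever an open
ball with center $y$ is disjoint from $\Gamma$ and has $x_1\in\Gamma$ on its
boundary. Then every integral curve of $X$ that meets $\Gamma$ lies in $\Gamma$.

(D) (Chow--Rashevskii.) If finitely many smooth vector fields and their
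brackets span $\R^N$ everywhere, any two points are joined by a chain of their
integral curves.

\section{From viscosity to vanishing viscosity solutions}

\begin{proposition}\label{approx}
Let $u$ be a locally Lipschitz viscosity solution of \eqref{main}, and let
$k(x_0,u(x_0))>0$. Then $u$ is a vanishing viscosity solution in a neighborhood
of $x_0$.
\end{proposition}

\begin{proof}
\emph{Normalization.} Assume $x_0=0$, $u(0)=0$, and replace $u,k$ by
$u(\rho x)/\rho$ and $\rho k(\rho x,\rho s)$, with $\rho$ small. Cutting off in
$B_2$, we obtain a function $v$ on the torus $\R^N/(6\mathbb Z)^N$ with $v=u$ in
$B_{3/2}$ and $|v|+|Dv|\le L_0$, where $L_0$ is independent of $\rho$. We modify
$k$ outside $B_{3/2}\times[-L_0-2,L_0+2]$ so that it is periodic in $x$ and
$\kappa/2\le k\le2\kappa$, where $\kappa=k(0,0)$. Since $\kappa$ is of order
$\rho$ and $|Dk|=O(\rho^2)$, both $\kappa$ and $\sup|Dk|/\kappa$ can be made as
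small as we wish.

Fix smooth periodic functions $d,\varpi$ with $d=1-|x|^2$ and $\varpi=|z|^2$ in
$B_{3/2}$, and $d\le-1$ elsewhere. Let $L_1=L_0+\sup|Dd|$ and $R=L_1+2$. Choose
a cutoff $\chi(p)$ equal to $1$ for $|p|\le R$ and to $0$ for $|p|\ge R+1$. Let
$v_i$ be mollifications of $v$ with $|v_i-v|\le1/i$. With $\e=1/i$ and
$\s_j=\s_j(\chi(Dw)Dw)$, consider on the torus the equation
\begin{equation}\label{pen}
\sum_jD^2w(\s_j,\s_j)=k(x,w)(\chi W)(Dw)
+\Lambda_i\big[(w-v_i-d)_+^3-(v_i-d-w)_+^3\big],
\end{equation}
where $\Lambda_i$ is large.

\emph{Existence.} Call $f$ the right hand side of \eqref{pen}. Let
$\mathcal Tw$ be the solution $\hat w$ of the linear equation
$\sum D^2\hat w(\s_j,\s_j)-\hat w=f-w$, whose data are computed from $w$. This
map is compact on $C^{1,\alpha}$. Solutions of $w=\lambda\mathcal Tw$ satisfy
\eqref{pen} with right hand side $\lambda f+(1-\lambda)w$, so they are bounded by
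the maximum principle. Where $|Dw|>R+1$ the operator has constant coefficients.
There, applied to $|Dw|^2+\Lambda w^2$, it gives at least
$(2\Lambda\e-C_i)|Dw|^2-C_i(\Lambda+1)$. Taking $\Lambda$ large, we obtain a
bound for $Dw$, depending on $i$. By (B) and Schauder theory, \eqref{pen} has a
solution $u_i\in C^4$.

\emph{Uniform bounds.} Let $\varrho_i$ be smooth, with
$d_+\le\varrho_i\le d_++1/i$. Suppose that $u_i-v_i-\varrho_i$ has a maximum
larger than $1/i$. At that point the right hand side of \eqref{pen} is at least
$\Lambda_ii^{-3}$, and the left hand side is at most
$C\|v_i+\varrho_i\|_{C^2}$. This is impossible for large $\Lambda_i$. The same
argument applies from below, so
\begin{equation}\label{c0}
|u_i-v|\le d_++3/i .
\end{equation}
Let $\MM$ be the linearization of \eqref{pen}, and put
$$\beta=3\Lambda_i\big[(u_i-v_i-d)_+^2+(v_i-d-u_i)_+^2\big].$$
Outside $B_{3/2}$ we have $\beta\ge3\Lambda_i$. Differentiating \eqref{pen} and
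using $|D(v_i\pm d)|\le L_1$, we find
$$\MM|Du_i|^2\ge2\QQ-C|Dk|+2\beta\qquad\text{where }|Du_i|\ge L_1+1 .$$
Also $\MM\varpi\ge c-C(\sqrt\QQ+\kappa)$ in $B_{3/2}$, and
$\MM\varpi\ge-C(1+\sqrt\QQ)$ everywhere. Here $c,C>0$ depend only on $n,L_0$.
So, where $|Du_i|\ge L_1+1$, the quantity $\MM(|Du_i|^2+\delta\varpi)$ is at
least $c\delta-C(\delta^2+\kappa+|Dk|)$ in $B_{3/2}$, and at least
$6\Lambda_i-C$ outside. Both numbers are positive if we choose first $\delta$
and then $\rho$ small. Hence $|Du_i|<L_1+1$ at the maximum of
$|Du_i|^2+\delta\varpi$. For small $\delta$ this gives $|Du_i|\le R$ everywhere.

\emph{Identification of the limit.} A subsequence of $u_i$ converges uniformly
to a function $\bar u$. By \eqref{c0}, $|\bar u-v|\le1$ and $\bar u=v$ outside
$B_1$. From the signs of the two penalizations, $\bar u$ is a subsolution of
\eqref{main} in $\{\bar u>v\}$ and a supersolution in $\{\bar u<v\}$.

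Suppose $\bar u\ne v$. Naming the two functions $w_1,w_2$ in a suitable order,
we have $m=\max(w_1-w_2)\in(0,1]$. In $O=\{w_1>w_2\}\subset B_1$, $w_1$ is a
subsolution and $w_2$ is a supersolution. Let $\gamma=cm$, with $c=c(n,L_0)$
small, and maximize
$$(1-\gamma)w_1(x)-w_2(y)-|(1-\gamma)x-y|^2/\delta$$
over $\overline B_1\times\overline B_1$. As $\delta\to0$, the maximum points
accumulate at a pair $(\bar x,\bar y)$ with $\bar y=(1-\gamma)\bar x$, where
$\bar x$ maximizes $(1-\gamma)w_1(x)-w_2((1-\gamma)x)$. This function differs
from $w_1-w_2$ by at most $C\gamma$. So $\bar x,\bar y\in O$ if $c$ is small. We
apply (A) to $(1-\gamma)w_1(\cdot/(1-\gamma))$ and $w_2$. Since $E$ is linear in
the Hessian, we obtain in the limit
$$k(\bar x,w_1(\bar x))\le(1-\gamma)\,k(\bar y,w_2(\bar y)).$$
The two arguments of $k$ are at distance at most $Cm$. Therefore
$c\kappa/2\le C\sup|Dk|$, which is false for small $\rho$.

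Thus $\bar u=v$. For large $i$ the penalizations vanish in $B_{1/2}$, where
$d\ge3/4$. There $u_i$ solves \eqref{sumsq}, and it is smooth by Schauder
theory.
\end{proof}

\section{From $Lip$ to $C^1$}

From now on $u_i$, $u$, $O$ and $L$ are as in Definition \ref{vvs}. We assume
that, near the graphs, $k\ge\kappa>0$ and all derivatives of $k$ are bounded.
Constants never depend on $i$. For $x_0\in O$, let $K(x_0)$ be the compact set
of all limits of sequences $Du_{i_l}(x_l)$ with $i_l\to\infty$ and $x_l\to x_0$.
For $x$ close to $x_0$ and $i$ large, $Du_i(x)$ is close to $K(x_0)$. The aim of
this section is to show that $K(x_0)$ is a single point.

\subsection{Continuity of the complex tangent space}

\begin{proposition}\label{conta}
For every $x_0\in O$, the function $a$ is constant on $K=K(x_0)$.
\end{proposition}

\begin{proof}
Assume $x_0=0$, $u(0)=0$. Choose $r_l\to0$ such that $u(r_lx)/r_l$ converges
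locally uniformly, and let $M_\infty$ be the graph of the limit. Call $p^*\in K$
a \emph{farthest point} if it maximizes $|p-c|$ on $K$ for some $c\in\R^N$. We
claim that then
\begin{equation}\label{leaf}
\Pi:=\Pi(a(p^*))\subset M_\infty .
\end{equation}

Replacing $c$ by $2c-p^*$, we may assume that $p^*$ is the only maximizer of
$F(p)=|p-c|^2$ on $K$. Put $F^*=F(p^*)$. Choose $i_l\to\infty$ and
$|x_l|\le r_l^2$ with $|u_{i_l}-u|\le r_l^2$ and $Du_{i_l}(x_l)\to p^*$. The
graphs $M_l$ of $v_l(x)=u_{i_l}(r_lx)/r_l$ converge to $M_\infty$. They solve
\eqref{maine} with curvature functions tending to $0$ in $C^1$. For
$Y\in M_\infty$, let $\overline F(Y)$ be the upper limit of $F(Dv_l)$ as
$l\to\infty$ and the point of $M_l$ tends to $Y$. Then $\overline F$ is upper
semicontinuous and $\overline F\le F^*$. The set
$\Gamma=\{\overline F=F^*\}\subset M_\infty$ is closed and contains $0$.

Suppose that $Y_0\in\Pi$ and that $B(Y_0,2\rho)$ is disjoint from $\Gamma$.
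Write $Y=Y'+Y''$ with $Y'\in\Pi$ and $Y''\perp\Pi$, and set
$$\psi(Y)=e^{-\Lambda|Y'-Y_0|^2}-\rho^{-2}|Y''|^2,\qquad\Lambda>n/\rho^2 .$$
Note that $\psi\le1$ and $\psi(0)>0$. The set $\Sigma=\{\psi\ge\psi(0)/2\}$ is
compact. On $\Sigma\cap\Gamma$ we have $|Y''|<\rho$, hence $|Y'-Y_0|>\rho$.
Therefore
\begin{equation}\label{pos}
\tr_\Pi D^2\psi>0\qquad\text{on }\Sigma\cap\Gamma .
\end{equation}
Fix $\delta>0$ and maximize $F(Dv_l)+\delta\psi$ on $M_l\cap\Sigma$. The maximum
is at least $F^*+\delta\psi(0)-o(1)$. So at the maximum point
$\psi\ge\psi(0)-o(1)$ and $F(Dv_l)\ge F^*-\delta-o(1)$. In particular this point
is interior for large $l$, and \eqref{lin} gives
$$0\ge2\QQ+\delta\tr(PD^2\psi)-C\delta\sqrt\QQ-o(1)
\ge\delta\tr(PD^2\psi)-C\delta^2-o(1).$$
Letting $l\to\infty$, we obtain $Y_\delta\in\Sigma\cap M_\infty$ and
$p_\delta\in K$ such that
$$\overline F(Y_\delta)\ge F(p_\delta)\ge F^*-\delta,\qquad
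\tr_{\Pi(a(p_\delta))}D^2\psi(Y_\delta)\le C\delta .$$
As $\delta\to0$, $p_\delta\to p^*$ and $Y_\delta$ accumulates on
$\Sigma\cap\Gamma$. This contradicts \eqref{pos}. So $\Pi\subset\Gamma$, which
proves \eqref{leaf}.

If $a_1\ne a_2$, the points of $\Pi(a_1)$ and $\Pi(a_2)$ with $z=J(a_1-a_2)$
have the same $t$ and different $s$. They cannot both lie on the graph
$M_\infty$. Hence all farthest points belong to one line $\ell=\{a(p)=a_0\}$.
Taking $c=-Re$ and letting $R\to\infty$, we see that every linear function
$e\cdot p$ attains its maximum over $K$ at a point of $\ell$. The choice
$e\perp\ell$ gives $K\subset\ell$.
\end{proof}

\subsection{An upper bound for the principal curvatures}

In the next lemma it is essential that the cubic error contains the factor
$\Theta$, and that the gradient term involves only the direction $\varphi Ae$.

\begin{lemma}\label{eigen}
Let $M$ be a smooth solution of \eqref{maine}. Suppose that at some point the
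largest principal curvature $\lambda_{\max}$ has the value $\lambda\ge1$, with
unit eigenvector $e$. Then there is a smooth function $g\le\lambda_{\max}$,
defined near the point, such that at the point $g=\lambda$ and
\begin{equation}\label{Lg}
\LL g\ge k\lambda^2-\lambda Q-4\lambda\Theta\sqrt Q-C\lambda
-4|\la\varphi Ae,\nabla g\ra| .
\end{equation}
The constant $C$ depends only on the $C^2$ norm of $k$.
\end{lemma}

\begin{proof}
Write $e=e_H+e_TT$ with $e_H\in H$, and put $\alpha=h(T,T)\le\lambda$ and
$T^\perp=T-e_Te$. Extend $e$ and $T^\perp$ by parallel transport along the
geodesics issuing from the point. Let $f$ be a smooth function with $f=0$ and
$\nabla f=-\theta\lambda\varphi e$ at the point, and define
$$g=\frac{h(e+fT^\perp,e+fT^\perp)}{|e+fT^\perp|^2}.$$
All that follows is computed at the point. Since $e$ is in the kernel of
$h-\lambda$, we have $\nabla g=(\nabla_eA)e$ and
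$$\nabla^2g(V,V)=(\nabla_V\nabla_Vh)(e,e)+4(Vf)(\nabla_Vh)(e,T^\perp)
+2(Vf)^2(\alpha-\lambda).$$
We take the trace with $P$. Using \eqref{simons}, $\varphi e\in H$ and the
symmetry of $\nabla h$, we get
\begin{equation}\label{g1}
\begin{split}
\tr(P\nabla^2g)={}&\tr(P\nabla_e\nabla_eh)+k\lambda^2-\lambda Q
-4\theta\lambda(\nabla_eh)(\varphi e,T)\\
&+4\theta\lambda e_T\la\varphi e,\nabla g\ra
+2\theta^2\lambda^2|e_H|^2(\alpha-\lambda).
\end{split}
\end{equation}
Along the geodesic with velocity $e$, \eqref{struct} gives
$$T'=\lambda\varphi e,\qquad T''=\lambda^2(e_Te-T)+\varphi\nabla g .$$
Differentiating \eqref{maine} twice along this geodesic, we obtain
\begin{equation}\label{g2}
\begin{split}
\tr(P\nabla_e\nabla_eh)={}&\nabla^2k(e,e)
+4\theta\lambda(\nabla_eh)(\varphi e,T)-2\theta\la\varphi AT,\nabla g\ra\\
&+2\theta\lambda^2\big(h(\varphi e,\varphi e)+\lambda e_T^2-\alpha\big).
\end{split}
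\end{equation}
When \eqref{g2} is inserted in \eqref{g1}, the terms
$(\nabla_eh)(\varphi e,T)$ cancel. What remains is
$$\LL g=\nabla^2k(e,e)+k\lambda^2-\lambda Q
+4\theta e_T\la\varphi Ae,\nabla g\ra+2\theta\lambda^2 I,$$
where
$I=h(\varphi e,\varphi e)+\lambda e_T^2-\alpha+\theta|e_H|^2(\alpha-\lambda)$.

Since $\alpha\le\lambda$, replacing $\theta$ by $1$ does not increase $I$. Also
$(\lambda-h)(e_H,e_H)=e_T^2(\lambda-\alpha)$, because $e_H=e-e_TT$. Hence
$$I\ge h(\varphi e,\varphi e)-\lambda|e_H|^2+e_T^2(\lambda-\alpha)
=h(\varphi e,\varphi e)-h(e_H,e_H)\ge-2\Theta|e_H|^2 .$$
By \eqref{skew}, $\lambda|e_H|=|\varphi Ae|\le\sqrt Q$. Finally
$\nabla^2k(e,e)=D^2k(e,e)-\lambda\,\p_\nu k\ge-C\lambda$, and \eqref{Lg}
follows.
\end{proof}

\begin{proposition}\label{semi}
For every $x_0\in O$ there are a ball $B$ centered at $x_0$ and a constant $C_0$
such that $D^2u_i\le C_0I$ in $B$ for all large $i$.
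\end{proposition}

\begin{proof}
Let $a_0$ be the value of $a$ on $K(x_0)$, let $\Pi_0$ be the orthogonal
projection on $\Pi(a_0)$, and let $Y_0=(x_0,u(x_0))$. On the graph $M_i$ of
$u_i$ put
$$\eta=-\la\nu,\p_s\ra=1/W\ge\eta_0:=(1+L^2)^{-1/2},\qquad\delta=\eta_0^2/4 .$$
We shall choose $\Lambda\ge1$ and then $\vartheta\le\min(\delta,1/\Lambda)$. By
Proposition \ref{conta} there is $\rho\le1$ such that, for large $i$,
$\|\Pi_H-\Pi_0\|\le\vartheta$ on $M_i\cap B(Y_0,\rho)$. In particular
$|\Pi_0\nu|\le\vartheta$ there. Below, $C$ does not depend on
$\Lambda,\vartheta,\rho$. Define
$$\omega=\eta-\delta\frac{|\nu|^2}\eta-\Lambda\frac{|\Pi_0\nu|^2}\eta,
\qquad\text{so that }\ \eta_0/2\le\omega\le1 .$$

We regard $\eta$ as a linear function of $\nu$, and $\omega$ as a homogeneous
function of degree one. If $\Pi$ is an orthogonal projection, the second
derivative of $|\Pi\nu|^2/\eta$ in a direction $\xi$ is
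$$\frac2\eta\Big|\Pi\xi-\frac{\eta(\xi)}\eta\,\Pi\nu\Big|^2 .$$
For $\xi\perp\nu$ this is at least $2|\xi|^2$ if $\Pi=I$, and at least
$|\Pi_H\xi|^2-C\vartheta^2|\xi|^2$ if $\Pi=\Pi_0$. From \eqref{jacobi} and the
chain rule we deduce
\begin{equation}\label{Lw}
\frac{\LL\omega}\omega\le-Q-2\delta Q-\Lambda\Theta^2+C\Lambda\vartheta Q+C,
\qquad|\nabla\omega|_P\le C\sqrt Q .
\end{equation}
Next,
$$\nabla\omega=(1+\delta\eta^{-2})\nabla\eta
-\Lambda\nabla(|\Pi_0\nu|^2/\eta).$$
Here $\nabla\eta=-AV$, where $V$ is the tangential part of $\p_s$. The component
of the last term in $H$ has length at most $C\Lambda\vartheta\sqrt Q$. So
\eqref{skew} gives, for every unit vector $e$,
\begin{equation}\label{cross}
|\la\varphi Ae,\nabla\omega\ra|\le C\Theta\sqrt Q+C\Lambda\vartheta Q .
\end{equation}

Let $\zeta=(\rho^2-|Y-Y_0|^2)^2$. By \eqref{jacobi},
$$|\nabla\log\zeta|\le C\zeta^{-1/2},\qquad
|\LL\log\zeta|\le C/\zeta+C\sqrt{Q/\zeta}.$$
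Consider the maximum of $\zeta\lambda_{\max}/\omega$ on $M_i\cap B(Y_0,\rho)$. We
may assume that it is attained at an interior point where
$\lambda=\lambda_{\max}\ge1$, since otherwise it is at most $2/\eta_0$. With $g$
as in Lemma \ref{eigen}, $\zeta g/\omega$ has a local maximum there. So
$\nabla\log g=\nabla\log\omega-\nabla\log\zeta$ and
$$0\ge\frac{\LL g}g-\frac{\LL\omega}\omega
+|\nabla\log\omega|_P^2-|\nabla\log g|_P^2+\LL\log\zeta .$$
The last three terms add up to at least $-C/\zeta-C\sqrt{Q/\zeta}$. Inserting
\eqref{Lg}, \eqref{Lw} and \eqref{cross}, we arrive at
$$0\ge\kappa\lambda+2\delta Q+\Lambda\Theta^2-C\Theta\sqrt Q
-C\Lambda\vartheta Q-C\sqrt{Q/\zeta}-C/\zeta .$$
Choose $\Lambda=1+C^2/(2\delta)$, and then $\vartheta$ so small that
$C\Lambda\vartheta\le\delta/2$. Young's inequality yields
$\kappa\lambda\zeta\le C'$. Thus $\lambda_{\max}$ is bounded above on
$M_i\cap B(Y_0,\rho/2)$, and the statement follows.
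\end{proof}

\begin{lemma}\label{conseq}
In the ball $B$, for large $i$, the function $w=u_i$ satisfies
\begin{gather}
|D^2w(X_j,X_l)|\le C,\qquad|D^2w(X_j,\p_t)|^2\le C(1+|w_{tt}|),\qquad
\e_i|w_{tt}|\le C,\label{bounds}\\
|X_ja|\le C,\qquad\sum_{j\le2n}D^2w(\s_j,\s_j)\ge\kappa/2 .\label{bounds2}
\end{gather}
\end{lemma}

\begin{proof}
The form $C_0I-D^2w$ is nonnegative. By \eqref{sumsq} its value on each $\s_j$,
$j\le N$, is bounded. The $X_j$ are bounded combinations of
$\s_1,\dots,\s_{2n}$, and $\sqrt{\e_i}\,\p_t$ is a bounded combination of
$\s_1,\dots,\s_N$. So \eqref{bounds} follows from the Cauchy--Schwarz
inequality. The bound for $X_ja$ comes from \eqref{da}. The last inequality
holds because $D^2w(\s_N,\s_N)\le C\e_i$.
\end{proof}

\subsection{Absence of corners}

\begin{proposition}\label{C1}
For every $x_0\in O$ the set $K(x_0)$ is a single point. Consequently $u\in
C^1(O)$ and $Du_i\to Du$ locally uniformly.
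\end{proposition}

\begin{proof}
Assume $x_0=0$, $u(0)=0$. Let $a_0$ be the value of $a$ on $K=K(0)$, and let
$q_-\le q_+$ be the extreme values of $q$ on $K$. We suppose that $q_-<q_+$ and
seek a contradiction. Let $u_r$ be the function \eqref{dil} with $x_1=0$ and
$a_1=a_0$.

\emph{The blow-up.} By Proposition \ref{semi},
$u_r-C(|z|^2+r^2t^2)$ is concave. Also $u(x)\le p\cdot x+C|x|^2$ near $0$ for
every $p\in K$. Since $p'=(J-q)a_0$, this gives
$$u_r\le\min(q_-t,q_+t)+C(|z|^2+r^2t^2).$$
For a bound from below, follow for unit time the integral curve of the field
$X_{rz}$ of $u_i$ that starts at $0$. By \eqref{bounds2}, along this curve
$|a-a_0|\le Cr|z|+o(1)$ as $i\to\infty$. The derivatives of $t$ and of $u_i$
along it are $ra\cdot z$ and $rJa\cdot z$. So at its endpoint
$$|t-ra_0\cdot z|+|u_i-rJa_0\cdot z|\le Cr^2|z|^2+o(1).$$
As $|\p_tu_i|\le L$, we conclude that $|u_r(z,0)|\le C|z|^2$ when $r|z|$ is
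small.

The $u_r$ are thus locally bounded and uniformly semiconcave. Along a sequence
$r\to0$ they converge locally uniformly in $\R^N$ to a function $u_\infty$. The
definition of $K$ gives $q_-\le\p_tu_\infty\le q_+$, and therefore
\begin{equation}\label{wedge}
u_\infty(0,t)=\min(q_-t,q_+t),\qquad u_\infty\le q_-t+C|z|^2 .
\end{equation}
Since $u$ is a viscosity solution of \eqref{main}, \eqref{scale} shows that
$u_\infty$ is a viscosity solution of
\begin{equation}\label{model}
\sum_{j,l}G^{jl}(a_0)\,D^2w(X_j,X_l)-k_0\sqrt{1+w_t^2}=0,
\qquad k_0=k(0,0)\sqrt{1+|a_0|^2}>0,
\end{equation}
where the $X_j$ are the fields \eqref{fields} of $w$.

\emph{A smooth solution touching $u_\infty$.} The functions
$u_\infty(z,t+s)-q_-s$ solve \eqref{model} and are nondecreasing in $s$. By
\eqref{wedge} they converge, as $s\to+\infty$, to a function
$w^*=q_-t+U(z)$ with $U(0)=0$. The limit is semiconcave, hence continuous, so the
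convergence is locally uniform and $w^*$ solves \eqref{model}. This means that
$$\sum G^{jl}(a_0)\,\p_j\p_lU=k_0\sqrt{1+q_-^2}$$
in the viscosity sense, so $U$ is smooth. We have $u_\infty\le w^*$, and the
closed set $\Gamma=\{u_\infty=w^*\}$ contains $0$.

\emph{Propagation.} Let $X_j^*$ be the smooth fields \eqref{fields} of $w^*$. Let
$B(y,R)$ be disjoint from $\Gamma$, with $x_1\in\Gamma$ on its boundary, and
suppose that $X_j^*(x_1)\cdot(x_1-y)\ne0$ for some $j$. Passing to an internally
tangent ball, we may assume that $x_1$ is the only point of $\Gamma$ in
$\overline{B(y,R)}$. Let $\psi=e^{-\Lambda|x-y|^2}-e^{-\Lambda R^2}$. For large
$\Lambda$, the linearization of \eqref{model} at $w^*$, applied to $\psi$, is
positive on a small closed ball $B'$ centered at $x_1$. So for small $\delta>0$
the left hand side of \eqref{model}, computed on $w^*-\delta\psi$, is negative in
$B'$. On the other hand, for small $\delta$, the function
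$u_\infty-(w^*-\delta\psi)$ is negative on $\p B'$ and vanishes at $x_1$. It has
an interior maximum, and this contradicts the fact that $u_\infty$ is a
subsolution.

By (C), $\Gamma$ is invariant under the flows of the $X^*_j$. By \eqref{bracket}
and $k_0\neq0$, these fields and their brackets span $\R^N$ everywhere. So
$\Gamma=\R^N$ by (D). But $u_\infty(0,t)=q_+t<q_-t=w^*(0,t)$ for $t<0$, a
contradiction.

Hence $q_-=q_+$, and $K$ is a point because it lies on the line $\{a=a_0\}$.
\end{proof}

\section{From $C^1$ to $C^\infty$}

We first estimate higher derivatives in terms of the second ones, for a class of
equations that includes the dilations of \eqref{sumsq}. We then apply this
estimate twice.

\subsection{A priori estimates for sums of squares}

\begin{lemma}\label{bern}
Let $w\in C^\infty(\overline B_1)$ solve $\sum_{j=1}^ND^2w(\s_j,\s_j)=f$, where
$\s_j$ and $f$ are smooth functions of $(x,w,Dw)$. Put $Z_j=\s_j\cdot D$. Assume
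that $\|w\|_{C^2(B_1)}\le M_0$ and that, for all smooth $\psi$,
\begin{equation}\label{horm}
|D\psi|\le M_0\Big(\sum_j|Z_j\psi|+\sum_{j,l}|[Z_j,Z_l]\psi|\Big)
\qquad\text{in }B_1 .
\end{equation}
Then $\|w\|_{C^m(B_{1/2})}\le C_m$ for every $m$. The constant depends only on
$m,N,M_0$ and on bounds for finitely many derivatives of $\s_j$ and $f$ on the
range of $(x,w,Dw)$.
\end{lemma}

\begin{proof}
Let $m\ge3$ and $R\le1$, and assume that $\Phi=(x,w,Dw,\dots,D^{m-1}w)$ is
bounded in $B_R$. By induction it is enough to bound $D\Phi$ in smaller balls.
Let $\MM$ be the linearization. Differentiate the equation up to $m-1$ times.
Apart from the terms forming $\MM$, derivatives of $w$ of order at least $m$
occur only in expressions $D^2(\p^\gamma w)(\p\s_j,\s_j)$ with $|\gamma|=m-2$.
These are horizontal derivatives of components of $\Phi$. Therefore
\begin{equation}\label{sys}
\MM\Phi=\sum_jF_j(\Phi)Z_j\Phi+F_0(\Phi),
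\end{equation}
with smooth coefficients $F_j,F_0$. Put
$$\GG=\sum|Z_j\Phi|^2,\quad\RR=|D\Phi|^2,\quad
\GG_2=\sum|Z_jZ_l\Phi|^2,\quad\RR_2=\sum|Z_jD\Phi|^2 .$$
The quantities $b$, $D\s_j$ and $\MM\s_j$ are bounded. The third derivatives in
$Db$ occur only through $Z_jD^2w$, so $|Db|\le C(1+\sqrt\GG)$. We differentiate
\eqref{sys}, and then use the product rule in $Z_l\Phi=\s_l\cdot D\Phi$. This
gives
$$|\MM D\Phi|+\sum_l|\MM Z_l\Phi|
\le C\big(\sqrt{\RR_2}+(1+\sqrt\GG)\sqrt\RR\big).$$
By \eqref{horm} we also have $\RR\le C(\GG+\GG_2)$. It follows that, for some
$c\in(0,1]$,
\begin{align*}
\MM\RR&\ge\RR_2-C(1+\sqrt\GG)\RR,\\
\MM\GG&\ge c\RR-C\GG-C\sqrt\GG\big(\sqrt{\RR_2}+(1+\sqrt\GG)\sqrt\RR\big),\\
\MM|\Phi|^2&\ge\GG-C .
\end{align*}

Let $\iota\in(0,1)$ and $\Xi=\sqrt\RR+\iota\GG$. Let $x_1$ maximize
$(R-|x|)^2\Xi$ in $B_R$, and put $\mu=\Xi(x_1)$ and $\rho=(R-|x_1|)/2$. We must
bound $\mu\rho^2$, and we may assume $\mu\ge1$. In $B(x_1,\rho)$ we have
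$\Xi\le4\mu$. In this ball consider
$$F=\frac\RR{\mu^2}+\frac{\iota\GG}\mu+C_1\iota|\Phi|^2
-21\,\frac{|x-x_1|^2}{\rho^2}.$$
Using $\sqrt\RR\le4\mu$ and
$C\iota\sqrt{\GG\RR_2}/\mu\le\RR_2/\mu^2+C^2\iota^2\GG$, we find
$$\MM F\ge\frac{c\iota\RR}\mu+(C_1-C)\iota\GG-C\sqrt\GG
-\frac{C(1+C_1)}{\rho^2},$$
with $C$ independent of $\iota$ and $C_1$. Fix $C_1=C+2$, and then $\iota$ so
that $C_1\iota|\Phi|^2\le1/4$. We obtain
\begin{equation}\label{MF}
\MM F\ge c\iota\mu\Big(\frac\RR{\mu^2}+\frac{\iota\GG}\mu\Big)-\frac{C'}{\rho^2}.
\end{equation}
The expression in parentheses is at most $20$ in the ball, and at least $3/4$ at
$x_1$. So $F$ is negative on the boundary and has an interior maximum. At that
point the expression in parentheses is at least $1/2$, and \eqref{MF} gives
$\mu\rho^2\le2C'/(c\iota)$.
\end{proof}

\subsection{A priori estimates for the regularized equation}

\begin{proposition}\label{C2}
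Every $x_0\in O$ has a neighborhood in which $|D^2u_i|\le C$ for all large $i$.
\end{proposition}

\begin{proof}
Take a closed ball $\overline{B(x_0,R)}\subset O$ in which Lemma \ref{conseq}
holds. By \eqref{bounds} it suffices to bound
$(R-|x-x_0|)^2|\p_t^2u_i|$ in this ball. Suppose that the maximum of this
function, attained at $x_i$, tends to infinity along a subsequence. Put
$$\mu_i=|\p_t^2u_i(x_i)|,\qquad\rho_i=(R-|x_i-x_0|)/2,\qquad r_i=\mu_i^{-1/2}.$$
Then $r_i/\rho_i\to0$, and $|\p_t^2u_i|\le4\mu_i$ in $B(x_i,\rho_i)$. Let
$\tilde u_i$ be the dilation \eqref{dil} of $u_i$ with $x_1=x_i$,
$a_1=a(Du_i(x_i))$ and $r=r_i$. For large $i$,
$\Psi(\overline B_1)\subset B(x_i,\rho_i)$.

By \eqref{scale} and \eqref{bounds}, the Hessian of $\tilde u_i$ has bounded
entries in the frame $\tilde X_j,\p_t$ on $B_1$. Then \eqref{da} and its vertical
case \eqref{key} bound $\tilde X_j\tilde a$ and $\p_t\tilde a$. Hence
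$|D\tilde a|\le C(1+|\tilde a|)$. Since $\tilde a(0)=0$, Gronwall's lemma bounds
$\tilde a$ in $B_1$. As $\tilde u_i(0)=0$ and $|\p_t\tilde u_i|\le L$, it follows
that $\|\tilde u_i\|_{C^2(B_1)}\le C$.

By \eqref{bounds}, $\e_i/r_i^2=\e_i\mu_i\le C$. So the coefficients
\eqref{tsigma} and the right hand side of the dilated equation have uniformly
bounded derivatives of every order. To check \eqref{horm}, freeze the matrix $S$
at a point. This changes the brackets of $\tilde\s_1,\dots,\tilde\s_{2n}$ at that
point by bounded combinations of these fields. By \eqref{bracket},
\eqref{scale} and \eqref{bounds2}, $\p_t$ is therefore a bounded combination of
the fields and their brackets. The same is then true of
$\p_j=\tilde X_j-\tilde a_j\p_t$.

Lemma \ref{bern} gives $\|\tilde u_i\|_{C^3(B_{1/2})}\le C$. Since
$|\p_t^2\tilde u_i(0)|=1$, the oscillation of $\p_t\tilde u_i$ in $B_{1/2}$ is
bounded below by a positive constant. But $\p_t\tilde u_i=(\p_tu_i)\circ\Psi$, and
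the diameter of $\Psi(B_{1/2})$ tends to zero. This contradicts Proposition
\ref{C1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Fix $x_0\in\Omega$. Complex conjugation replaces $u(z,t)$ by $-u(\bar z,t)$ and
reverses the sign of the curvature, so we may assume $k(x_0,u(x_0))>0$. By
Proposition \ref{approx}, $u$ is a vanishing viscosity solution in a
neighborhood $O$ of $x_0$. Shrinking $O$ and discarding finitely many $u_i$, we
have $k\ge\kappa>0$ near the graphs. By Proposition \ref{C2}, the $u_i$ are
bounded in $C^2$ on a ball centered at $x_0$. There \eqref{bracket} and
\eqref{bounds2} give \eqref{horm}, uniformly in $i$, as in the previous proof.
We dilate this ball to $B_1$ and apply Lemma \ref{bern}. All derivatives of the
$u_i$ are then bounded near $x_0$, independently of $i$. Hence $u$ is smooth
near $x_0$.
\end{proof}

\end{document}
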